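\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem*{mainthm}{Norm Rigidity Theorem~\ref{main}}
\newtheorem*{mostowcor}{Mostow Corollary~\ref{mostow}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\scl{\textnormal{scl}}
\def\rot{\textnormal{rot}}
\def\Face{\textnormal{Face}}
\def\supp{\operatorname{supp}}
\def\dist{\textnormal{dist}}
\def\Out{\textnormal{Out}}
\def\PSL{\textnormal{PSL}}

\begin{document}

\title{Mostow rigidity for stable commutator length}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a noncyclic torsion-free hyperbolic group $G$ is determined by its $\scl$ norm. For two such groups, every linear isometry from $B_1^H(G)$ onto $B_1^H(G')$ is induced, up to sign, by an isomorphism. The symmetry group of the unit ball is $\{\pm1\}\times\Out(G)$.

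In particular, a closed hyperbolic manifold of dimension at least three, with the lengths of all its geodesics, can be recovered from one abstract normed vector space.
\end{abstract}

\maketitle

\section{Introduction}

A closed hyperbolic manifold of dimension at least three is determined by its fundamental group, so its geometry ought to be visible in natural invariants of that group. Gromov \cite{Gromov} made this explicit for volume, which is proportional to the $\ell^1$ norm of the fundamental class. The corresponding norm for surfaces with boundary is {\em stable commutator length}. For a hyperbolic group $G$ it is a norm on the space $B_1^H(G)$ of homologically trivial finite combinations of conjugacy classes. How much of $G$ does this normed space remember?

Calegari and Walker \cite{CW} proved that a random word of length $n$ in the commutator subgroup of a free group of rank $k$ has $\scl$ asymptotic to $n\log(2k-1)/(6\log n)$, and that random slices of the unit ball are nearly octahedra. They conjectured a similar formula in hyperbolic groups and manifolds, which would recover the length of a random geodesic from bounded cohomology. Calegari and Maher \cite{CM} obtained the order of magnitude in all hyperbolic groups. Statements of this kind are asymptotic, concern typical elements, and presuppose that we know which vectors represent group elements.

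We show that the norm alone, with no distinguished basis, lattice or group action, remembers the entire group.

\begin{mainthm}
Let $G$ and $G'$ be noncyclic torsion-free hyperbolic groups, and let $T:B_1^H(G)\to B_1^H(G')$ be a linear bijection preserving $\scl$. Then $T=\pm\rho_*$ for an isomorphism $\rho:G\to G'$. The sign is unique, and $\rho$ is unique up to conjugacy.
\end{mainthm}

Thus the linear symmetry group of the unit ball is $\{\pm1\}\times\Out(G)$. For a closed surface this is an analogue of Royden's theorem on the isometries of Teichm\"uller space. In higher dimensions it gives the following.

\begin{mostowcor}
Closed hyperbolic manifolds $M,M'$ of dimension at least three are isometric if and only if $B_1^H(\pi_1M)$ and $B_1^H(\pi_1M')$ are linearly isometric. Every linear isometry from one space onto the other takes each homologically trivial closed geodesic to a closed geodesic of the same length.
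\end{mostowcor}

The earlier results on isometries of $\scl$ that we know of construct isometric {\em embeddings}, and these are plentiful: see Calegari--Walker \cite{CWiso} for random homomorphisms of free groups and Marchand \cite{Marchand} for subsurfaces. The closest precedent in the direction of rigidity is Calegari's theorem \cite{Faces} that a surface with boundary determines a codimension one face of the unit ball of its fundamental group. We use this theorem throughout.

\medskip

The proof recovers subgroups from faces. Call a subspace {\em saturated} if it contains the whole face of each of its vectors. We show that generic free subgroups give saturated subspaces (\S\ref{generic}), and that every saturated subspace comes from a malnormal family of subgroups (\S\ref{saturated}). It follows that an isometry permutes closed geodesics, up to scale (\S\ref{curves}). We then recognize surfaces and assemble the resulting homeomorphisms into a homomorphism (\S\S\ref{patching}--\ref{proof}).

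The main difficulty is that the theory of extremal surfaces, which controls the norm in a free group, is not available in a general hyperbolic group. Our substitute (\S\ref{pants}) is that nearly extremal surfaces can be reglued so as to exhibit pairs of pants which lie {\em exactly} in a given face.

We work with finite chains, as in \cite{CW}. We do not treat the Banach completion (see Question~\ref{question}), nor the asymptotic formula conjectured in \cite{CW}.

\section{Stable commutator length}

Throughout, $G$ and $G'$ are noncyclic torsion-free hyperbolic groups. Our general reference is \cite{scl}.

\subsection{Definitions}

For a group $K$, let $C(K)$ be the real vector space generated by symbols $[g]$ subject to $[g^n]=n[g]$ and $[hgh^{-1}]=[g]$. We write $B(K)$ for $B_1^H(K)$, the kernel of $C(K)\to H_1(K;\R)$. It is spanned by the {\em pants}
$$P(a,b)=[a]+[b]-[ab].$$
A {\em surface in $K$} is a compact oriented surface $S$ mapping to a classifying space for $K$. It has a boundary $\partial S\in B(K)$. We normalize by $\|x\|=4\,\scl(x)$. For rational $x$ this is the infimum of $-2\chi^-(S)/N$ over surfaces with $\partial S=Nx$, where $\chi^-$ ignores discs and spheres. One may require every boundary component to cover a loop of $x$. In particular $\|P(a,b)\|\le2$. On $B(G)$ this is a norm \cite{CF}.

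The {\em defect} of $\psi:K\to\R$ is $\sup|\psi(a)+\psi(b)-\psi(ab)|$, and its homogenization is $\bar\psi(g)=\lim\psi(g^n)/n$. Since $4\,\scl$ is the stable filling norm in the bar complex, Bavard duality takes the form
\begin{equation}\label{dual}
\|x\|=\max\{\bar\psi(x):\ \psi\text{ has defect}\le1,\ \psi(g^{-1})=-\psi(g)\};
\end{equation}
see \cite[\S\S2.5--2.6]{scl}. For {\em homogeneous} $\phi$ of defect at most $1$ one has $2\phi(x)\le\|x\|$.

An {\em axis} is a maximal cyclic subgroup of $G$. We also think of it as a geodesic, on which the subgroup acts by translation. A {\em curve} is a conjugacy class of axes. The space $C(G)$ has one coordinate for each curve, and $\supp$ denotes the set of curves occurring in a chain or a subspace. For $K\le G$ we also write $C(K)$ and $B(K)$ for the images in $C(G)$, and $\|\cdot\|_K$ for the norm computed in $K$. If $K$ is malnormal then $C(K)\to C(G)$ is injective, and $K$ contains every axis that it meets nontrivially.

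\subsection{Faces}

\begin{definition}
Write $y\preceq x$ if $\|x-ty\|+t\|y\|=\|x\|$ for some $t>0$, and let $\Face(x)=\{y:y\preceq x\}$. A subspace $W$ is {\em saturated} if $\Face(x)\subset W$ for all $x\in W$. A connected surface $S$ with $\chi(S)<0$ is {\em efficient} if $\|\partial S\|=-2\chi(S)$.
\end{definition}

For $x\ne 0$, the set $\Face(x)$ is the cone on the smallest face of the unit ball containing $x/\|x\|$. The norm is additive on it, and $\preceq$ is transitive.

Hyperbolic surfaces will be compact and oriented, with nonempty geodesic boundary. We write $\rot_S$ for the rotation quasimorphism of $S$, which is homogeneous of defect $1$.

\begin{theorem}[Calegari \cite{Rational,Faces}]\label{cal}
Let $F$ be a finitely generated free group.
\begin{enumerate}
\item The norm is piecewise rational linear on each finite dimensional rational subspace of $B(F)$, and the infimum over surfaces is attained for rational chains.
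\item Let $F=\pi_1S$ for a hyperbolic surface $S$. A rational chain $y$ satisfies $\|y\|=2\,\rot_S(y)$ if and only if a multiple of it bounds a positively immersed surface in $S$. For every $y\in B(F)$, the chain $y+t\,\partial S$ satisfies this equality when $t$ is large.
\end{enumerate}
\end{theorem}

By (1), every $x\in B(F)$ is a positive combination of chains $\partial S\preceq x$, where $S$ is efficient and its boundary components cover curves of $\supp x$.

By (2), $S$ is efficient in $\pi_1S$, and $\Face(\partial S)=\{y:\|y\|=2\,\rot_S(y)\}$ spans $B(F)$. The boundary curves of $S$ are exactly the curves whose coefficient does not change sign on this face. Indeed, a positively immersed surface covers $\partial S$ nonnegatively, while any other coefficient vanishes at the interior point $\partial S$.

A finitely generated noncyclic subgroup of $\pi_1S$ has a convex {\em core} $Q$, which embeds in a finite cover of $S$ \cite{Scott}. Hence $Q$ is efficient and $\partial Q\preceq\partial S$.

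\begin{lemma}\label{efficient}
Let $S$ be an efficient surface in $G$. Then $\pi_1S$ injects into $G$, every core $Q$ in $S$ is efficient in $G$ with $\partial Q\preceq\partial S$, and $B(\pi_1S)$ lies in the span of $\Face(\partial S)$.
\end{lemma}
\begin{proof}
The map $B(\pi_1S)\to B(G)$ does not increase norms and preserves that of $\partial S$. So it is isometric on the face of $\partial S$, and sends this face into the face of the image. A nontrivial kernel would contain a subgroup whose core has boundary $0$ in $B(G)$.
\end{proof}

\subsection{Hyperbolic groups}

We use three theorems about $G$.

\begin{theorem}[Nica--\v Spakula \cite{NS}, following Mineyev]\label{ns}
There is a left-invariant roughly geodesic metric $d$ on $G$, quasi-isometric to a word metric, whose Gromov product extends continuously to $G\cup\partial G$, and for which $\lambda(p,q)=e^{-(p|q)}$ satisfies Ptolemy's inequality
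$$\lambda(p,q)\lambda(r,s)\le\lambda(p,r)\lambda(q,s)+\lambda(p,s)\lambda(q,r).$$
\end{theorem}

\begin{theorem}[Kapovich \cite{Kapovich}]\label{kap}
Every noncyclic subgroup of $G$ contains a free group of rank two which is malnormal and quasiconvex in $G$.
\end{theorem}

\begin{theorem}[Bogopolski--Ventura \cite{BV}]\label{bv}
Let $f_1,f_2$ be homomorphisms from a finitely generated group to $G$. If $f_1(g)$ and $f_2(g)$ are conjugate for every $g$, then $f_1$ and $f_2$ are conjugate.
\end{theorem}

Let $\tau(g)=\lim d(1,g^n)/n$. The {\em length} of $\sum t_i[g_i]$ is $\sum|t_i|\tau(g_i)$. On $B(G)$ the norm is at most a constant times the length, as one sees by using pants to cut each loop into generators.

\begin{lemma}\label{transverse}
Let $\{F_i\}$ be a finite malnormal family of quasiconvex subgroups, and let $L$ be a noncyclic subgroup not conjugate into any $F_i$. Then $L$ has a finitely generated noncyclic subgroup whose projections to the cosets of the $F_i$ have uniformly bounded diameter. In particular, some element of $L$ is not conjugate into any $F_i$.
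\end{lemma}
\begin{proof}
By malnormality there are noncommuting $a,b\in L$ which do not lie in a common conjugate of any $F_i$. Take $\langle a^Nb^N,b^Na^N\rangle$ with $N$ large. Its geodesics alternate between segments of axes of conjugates of $a$ and $b$, each of $N$ or $2N$ periods. Boundedly many cosets pass near a given point. So, by pigeonhole, a coset which follows such a segment is stabilized by a power of the corresponding conjugate, and hence by the conjugate itself. No coset can therefore follow two consecutive segments.
\end{proof}

\section{Finding pants in a face}\label{pants}

\subsection{Pleated surfaces}

Let $S$ be a surface in $G$ whose boundary components are nontrivial in $G$. Each boundary line of the universal cover determines an axis. Call $S$ {\em taut} if every component has boundary and $\chi<0$, and no essential simple arc lifts to an arc between two lines with the same axis. The next lemma adapts Thurston's pleated surfaces \cite{Thurston}, using Penner's $\lambda$-lengths.

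\begin{lemma}\label{pleat}
A taut surface has a hyperbolic metric in which the geodesic representing $g$ has length at least $\tau(g)$, with equality for boundary components.
\end{lemma}
\begin{proof}
To each boundary line $p$ assign the attracting point $\xi_p\in\partial G$ of its boundary element. Choose an ideal triangulation of the interior of $S$. By tautness $\lambda(\xi_p,\xi_q)>0$ on its edges. Lay out the lifted triangles in the hyperbolic plane, choosing vectors $V_p\in\R^2/\pm1$ with $|V_p\wedge V_q|=\lambda(\xi_p,\xi_q)$ on edges, and adjacent triangles on opposite sides of their common edge.

We have $\lambda(g\xi,g\eta)=j(g,\xi)j(g,\eta)\lambda(\xi,\eta)$, where $j$ is an exponentiated Busemann cocycle. At the attracting point of $g$ it equals $e^{-\tau(g)/2}$, and $j(g^n,\xi)\asymp e^{-n\tau(g)/2}$ unless $\xi$ is the repelling point. So the layout has a holonomy $\varrho:\pi_1S\to\PSL(2,\R)$ with $V_{gp}=j(g,\xi_p)\varrho(g)V_p$. The completion of this structure has geodesic boundary of the required lengths.

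We claim $\lambda(\xi_p,\xi_q)\le|V_p\wedge V_q|$ for {\em all} $p,q$. Induct on the number of edges separating $p$ from $q$. If $rs$ is the first such edge, compare Ptolemy's inequality for $p,q,r,s$ with Ptolemy's equality for the vectors, and divide by $\lambda(\xi_r,\xi_s)=|V_r\wedge V_s|$. Consequently
$$\lambda(\xi_p,g^n\xi_q)\le j(g^n,\xi_q)\,|V_p\wedge\varrho(g)^nV_q|.$$
For suitable $p,q$ the left side is bounded below, so $\varrho(g)$ has translation length at least $\tau(g)$.
\end{proof}

Suppose two boundary lines at distance $\ell$ have boundary elements $a,b$ and distinct axes $v,w$, lying over a fixed finite set of curves. For large $n$, the geodesic representing $a^nb^n$ has length $n\tau(a)+n\tau(b)+4\log\sinh(\ell/2)+o(1)$. Since such axes have bounded overlap, $\tau(a^nb^n)\ge n\tau(a)+n\tau(b)+2\,\dist(v,w)-O(1)$. Therefore
\begin{equation}\label{arc}
\dist(v,w)\le2\log\sinh(\ell/2)+O(1).
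\end{equation}
In particular $\ell$ is bounded away from $0$. Call the $G$-orbit of $(v,w)$ the {\em type} of the oriented arc between the lines. By \eqref{arc}, arcs of bounded length have finitely many types.

\subsection{Persistent arcs}

\begin{proposition}\label{persistent}
Let $0\ne x\in B(G)$. There is a $G$-invariant graph $\Gamma$, whose vertices are the axes over $\supp x$, with the following properties.
\begin{enumerate}
\item No vertex is isolated. For each edge $(v,w)$ there are nontrivial $a\in v$ and $b\in w$ with $\|P(a,b)\|=2$ and $P(a,b)\preceq x$.
\item Choose a component of $\Gamma$ in each orbit, let $K_j$ be their stabilizers, and write $x=\sum x_j$ with $x_j\in C(K_j)$ accordingly. For every $\epsilon>0$ there are $e_j\in C(K_j)$ of length at most $\epsilon$ such that
$$x_j+e_j\in B(K_j),\qquad \sum\|x_j+e_j\|_{K_j}\le\|x\|+\epsilon.$$
\end{enumerate}
\end{proposition}

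Letting $\epsilon\to0$, we see that $x_j$ lies in $B(G)$ and in the closure of $B(K_j)$, and that $\sum\|x_j\|=\|x\|$.

\begin{proof}
Choose rational chains $x^{(n)}\to x$ with the same support, and surfaces $S=S_n$ with $\partial S=Nx^{(n)}$ and $-2\chi^-(S)/N\to\|x\|$, whose boundary components lie over $\supp x$. We may assume $S$ is taut. Indeed, cutting along an offending arc preserves the chain $\partial S$ and the curves involved, and lowers $-\chi^-$; we then cap trivial boundary components and discard closed components, discs and annuli. Give $S$ the metric of Lemma~\ref{pleat}. Constants below do not depend on $n$.

The cut locus of $\partial S$ is a spine with $O(N)$ edges. Each edge is equidistant from two boundary lines and is dual to the orthogeodesic between them. These {\em dual arcs} are disjoint, simple and essential. Their lengths are bounded below by \eqref{arc}, so each edge of the spine projects to intervals of bounded length in $\partial S$. In particular $\partial S$ has length $O(N)$.

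Call a type {\em persistent} if, for some $r,c>0$ and infinitely many $n$, at least $cN$ dual arcs of length at most $r$ have that type. The edges of $\Gamma$ are the pairs of persistent type.

\smallskip
(1) Let $h$ be the normal distance from $\partial S$ to the spine. The integral of $\sinh h$ over $\partial S$ is the area, which is $O(N)$. The part of $\partial S$ over a given curve of $\supp x$ has length at least $cN$, so $h$ is bounded on half of that part. Thus a definite multiple of $N$ dual arcs of bounded length start there. They have finitely many types, and one of these is persistent.

Now fix a persistent type $(v,w)$, and $cN$ arcs of this type and of bounded length, oriented from $v$ to $w$. For such an arc $\alpha$, let $\alpha_-,\alpha_+$ be the arcs of the family whose tails precede and follow its tail along $\partial S$. Define $\beta_-,\beta_+$ in the same way using heads. As $\partial S$ has length $O(N)$, for half of the $\alpha$ these four arcs lie at bounded distance from $\alpha$. Pass to a finite cover with no short closed geodesics, multiplying $N$ by its degree. Each such group of five arcs then lies in an embedded ball of bounded radius. Boundary lines bound disjoint half-planes, so a bounded ball meets boundedly many arcs of the family. We may therefore select a definite multiple of $N$ disjoint balls.

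In each ball, cut along $\alpha_-$ and $\alpha_+$ and reglue them crosswise. This is possible because they have the same type. Do the same with $\beta_-$ and $\beta_+$. The new surface has the same boundary chain and Euler characteristic, and its components have $\chi<0$, being unions of hexagons. The arc $\alpha$ now joins two boundary circles, representing elements $a\in v$ and $b\in w$. By \eqref{arc}, applied to the lines at the heads of $\alpha,\alpha_\pm$ and at the tails of $\alpha,\beta_\pm$, there are finitely many possibilities for $(a,b)$.

So for fixed $(a,b)$ and $t>0$, and infinitely many $n$, the new surface contains $(t+o(1))N$ disjoint essential pairs of pants with boundary $P(a,b)$. Removing them and passing to the limit gives $\|x-tP(a,b)\|\le\|x\|-2t$. This proves (1).

\smallskip
(2) Fix a large $R$. By the coarea formula, for some $r\le R$ the frontier of the $r$-neighborhood of $\partial S$ has length $O(N/R)$. An edge of the spine meeting this neighborhood does so in a segment of length at most $2R+O(1)$, and its dual arc has length at most $2R$. Only $o(N)$ of these edges have nonpersistent type. Cut the neighborhood along those, and fill in complementary discs.

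We obtain an essential subsurface $\Sigma\supset\partial S$, so $-\chi(\Sigma)\le-\chi(S)$. Its additional boundary has length $O(N/R)+o(N)$. Every loop in $\Sigma$ can be moved to cross the spine only in persistent edges. Hence the fundamental group of each component stabilizes a component of $\Gamma$. Let $Ne_j$ be the additional boundary of the components belonging to $K_j$, and absorb $x_j^{(n)}-x_j$ into $e_j$. By Lemma~\ref{pleat}, its length is at most $\epsilon$ if $R$ and then $n$ are large.
\end{proof}

\subsection{Wide collars}

We also need a coarse version of the principle that a geodesic with a wide tube has large $\scl$; compare \cite{Length}.

\begin{lemma}\label{collar}
Given an axis $v=\langle\gamma\rangle$ and $\eta>0$, there is $r$ with the following property. Let $K\supset v$ be a subgroup in which distinct conjugates of $v$ are at least $r$ apart. Then $K$ has a homogeneous quasimorphism $\phi$ of defect at most $20\eta$, with $\phi(\gamma)=\tau(\gamma)$ and $|\phi|=O(\tau)$. It vanishes on every element whose axis is at least $r$ from all these conjugates.
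\end{lemma}
\begin{proof}
For a $K$-conjugate $A$ of $v$, with endpoints $A^\pm$, put
$$u_A(p,q)=(q|A^+)-(q|A^-)-(p|A^+)+(p|A^-).$$
Ptolemy's inequality gives $|u_A(p,q)|=O(e^{-D})$ when $D=\dist(A,[p,q])$ is large. Let $\Phi$ be the odd piecewise linear function which vanishes on $[0,\eta]$, has slope $2$ on $[\eta,2\eta]$, and is the identity beyond. Set $f(p,q)=\sum_A\Phi(u_A(p,q))$. Only axes within some distance $D_\eta$ of $[p,q]$ contribute. If $r\gg D_\eta$ they follow well separated subsegments, so $|f(p,q)|=O(d(p,q)+1)$.

Around a triangle the three values of $u_A$ sum to zero. So $A$ contributes to the coboundary of $f$ at most $3\eta$, and at most four times the smallest of the three absolute values. The triangle is close to a tripod. The $k$th contributing axis along a leg is at least $(k-1)r/2-O(D_\eta)$ from the opposite side. Summing over the three legs, the coboundary is at most $10\eta$ for large $r$.

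Let $\phi$ be the homogenization of $g\mapsto f(p,gp)$. It is independent of $p$, and taking $p$ on the axis of $g$ gives the stated values.
\end{proof}

\section{Generic subgroups}\label{generic}

\subsection{Closed subgroups}

\begin{definition}
A finite malnormal family $\{F_i\}$ of noncyclic quasiconvex free subgroups is {\em closed} if $\bigoplus B(F_i)$ is saturated in $B(G)$, and $\|\sum x_i\|=\sum\|x_i\|_{F_i}$ for $x_i\in B(F_i)$.
\end{definition}

To produce closed families we extend quasimorphisms by summing over cosets, as in Hull--Osin \cite{HO} and Frigerio--Pozzetti--Sisto \cite{FPS}. Here the defect must not increase at all. In this section we use a $\delta$-hyperbolic Cayley graph of $G$.

\begin{proposition}\label{criterion}
For each $L\ge1$ there is $\kappa>0$ with the following property. Suppose finitely many noncyclic subgroups $F_i$ act freely and cocompactly on simplicial trees $A_i$, with equivariant $(L,\theta)$-quasi-isometric embeddings in the Cayley graph, where $\theta>\delta$. Suppose that translates of the trees belonging to distinct cosets project to each other with diameter at most $\theta$, and that each $F_i$ has critical exponent less than $\kappa/\theta$ on $A_i$. Then $\{F_i\}$ is closed.
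\end{proposition}
\begin{proof}
Malnormality and quasiconvexity are immediate. The translates of the trees, together with the points of $G$, satisfy the usual projection axioms with constant $O_L(\theta)$. Bestvina--Bromberg--Fujiwara--Sisto \cite[Thm.~4.1 and its proof]{BBFS} show that the projections can be moved equivariantly by $O_L(\theta)$ so that, for some $\theta'=O_L(\theta)$,
\begin{equation}\label{strong}
d_A(X,Y)>\theta'\quad\Longrightarrow\quad\pi_X(A)=\pi_X(Y).
\end{equation}
Here $d_A$ is the distance between projections to $A$. Replacing each projection by its center and subdividing, we take projections to be vertices. Let $\Theta\ge4\theta'$ be a large multiple of $\theta$, and choose $\kappa$ so that $s=\kappa/\theta$ satisfies $48s\Theta\le1$.

Let $x=\sum x_i$, and choose $\psi_i$ on $F_i$ attaining \eqref{dual} for $x_i$. Fix a vertex $o\in A_i$. For $p\in A_i$, let $\mu_p$ be the probability measure on $F_i$ proportional to $e^{-sd(p,ho)}$, with distance measured in the tree. It has a finite first moment, and $\mu_q\ge e^{-2sd(p,q)}\mu_p$. Put
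$$\Psi(p,q)=\iint\psi_i(a^{-1}b)\,d\mu_p(a)\,d\mu_q(b),\qquad c(p,q,r)=\Psi(p,q)+\Psi(q,r)+\Psi(r,p).$$
As $c$ averages an alternating function bounded by $1$,
\begin{equation}\label{slack}
|c(p,q,r)|\le1-e^{-2sd(p,q)}\le2s\,d(p,q).
\end{equation}
If $p=p_0,\dots,p_m=q$ is a geodesic, let
$$f(p,q)=\Psi(p,q)-\sum\Psi(p_k,p_{k+1})=-\sum c(p,p_k,p_{k+1}).$$
Then $f$ has coboundary $c$, and $|f(p,q)|\le2s\,d(p,q)$. The homogenization of $h\mapsto f(o,ho)$ is $\bar\psi_i$ plus a homomorphism. Transport $f$ to all translates, and for $p,q\in G$ set
$$\phi(p,q)=\sum_{A:\ d_A(p,q)>\Theta}f(\pi_Ap,\pi_Aq).$$
We also write $\phi(g)=\phi(1,g)$. For two points of $A_i$ no other tree contributes, so $\bar\phi(x)=\sum\|x_i\|_{F_i}$.

We estimate the coboundary of $\phi$ on three points. Say that $A$ is {\em active} if their projections to $A$ are distinct and two of them are more than $\Theta$ apart. Other trees contribute zero.

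Suppose $A$ and $A'$ are distinct and active. By \eqref{strong}, at most one of the three points has $d_A(A',\cdot)>\theta'$, since their projections to $A'$ are distinct. So two projections to $A$ are within $2\theta'$ of each other, and the third point, the {\em outlier} of $A$, projects far from them. This outlier projects to $\pi_{A'}(A)$ in $A'$, so it is not the outlier of $A'$.

There are thus two cases. In the first, exactly one tree is active, its three distances exceed $\Theta$, and the coboundary is a single value of $c$. In the second, at most three trees are active and each has a distance at most $\Theta$. Each then contributes at most $8s\Theta$ by \eqref{slack}, for a total of at most $1/2$. So $\phi$ has defect at most $1$, and $\|x\|=\sum\|x_i\|_{F_i}$.

Finally let $0\ne y\preceq x$, and let $P(a,b)\preceq y$ be given by Proposition~\ref{persistent}. We claim $\langle a,b\rangle$ is conjugate into some $F_i$. If not, Lemma~\ref{transverse} and \eqref{slack} give a finitely generated noncyclic subgroup on which $\phi$ has defect less than $1$. Its core $Q$ then has $\bar\phi(\partial Q)<-2\chi(Q)$. But $Q$ is efficient and $\partial Q\preceq x$, and $\bar\phi$ equals the norm on $\Face(x)$. This proves the claim.

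By malnormality, the stabilizer of each component of the graph of $y$ is conjugate into some $F_i$. So $y=\sum y_i$, where $y_i\in C(F_i)$ is homologous in $F_i$ to arbitrarily short chains. Since $F_i$ is quasiconvex, $y_i\in B(F_i)$.
\end{proof}

\begin{corollary}\label{factors}
If $F=F_0*F_1*\dots*F_k$ is closed and $F_1,\dots,F_k$ are noncyclic, then $\{F_1,\dots,F_k\}$ is closed.
\end{corollary}
\begin{proof}
Apply the proposition in the Cayley tree of $F$, with $L=1$ and $\theta$ small. A closed family in a closed subgroup is closed.
\end{proof}

\subsection{Random words}

\begin{definition}
A finite tuple of sequences $u=(u_n)$ in $G$ is {\em generic} if each $|u_n|\asymp n$, and any two translates of the geodesics $[1,u_n]$ project to each other with diameter $O(\log n)$, unless they are the same translate of the same member.
\end{definition}

We suppress $n$. An assertion about a generic tuple and finitely many fixed elements is understood to hold for all large $n$. Part (3) below should be compared with the theorem of \cite{CWiso} that random homomorphisms of free groups are isometric.

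\begin{lemma}\label{gen}
\begin{enumerate}
\item A tuple stays generic if a member $u$ is replaced by $au^{\pm1}b$ with $a,b$ fixed, or if two members are replaced by their product.
\item Given finitely many generic tuples and a noncyclic subgroup $L$, some sequence in $L$ extends each of them to a generic tuple.
\item Let $v_0,\dots,v_k$ be fixed axes over distinct curves, and let the $w_i$ and $u_j$ form a generic tuple. Then
$$F=v_0*w_1v_1w_1^{-1}*\dots*w_kv_kw_k^{-1}*\langle u_1\rangle*\dots*\langle u_l\rangle$$
embeds in $G$, and is closed if it is noncyclic. It contains no fixed curve other than those of the $v_i$.
\item If $g\ne1$ is fixed and $(u_j)$ is generic, every hyperbolic surface with fundamental group $\langle g,u_1,\dots,u_l\rangle$ is efficient in $G$.
\end{enumerate}
\end{lemma}
By Corollary~\ref{factors}, the factor $v_0$ in (3) and the element $g$ in (4) may be omitted.
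\begin{proof}
(1) The new geodesics lie within $O(\log n)$ of the old ones or of their concatenation. A long overlap of new geodesics therefore contains a long overlap of old ones.

(2) Take a random reduced word of length $n$ in the subgroup $J\le L$ of Theorem~\ref{kap}. An overlap of length $\ell$ with a given geodesic forces a subword of length proportional to $\ell$ to be one of $O(n^2)$ specified elements. A long self-overlap comes from an element of $J$, by malnormality and quasiconvexity, so it forces a subword to recur, possibly inverted. When $\ell$ is a large multiple of $\log n$, both events have probability tending to $0$; compare \cite[\S2]{CW}.

(3) Form a graph with a base vertex, a loop there for $v_0$ and for each $u_j$, and an edge $w_i$ ending in a loop for each other $v_i$. Label it by geodesic words, and map its universal cover $A$ to the Cayley graph. A reduced path consists of {\em long} segments, which are translates of the generic geodesics, separated by {\em periodic} segments along axes.

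A long segment overlaps a periodic one by $O(\log n)$, since otherwise it would have a long overlap with its own translate. Distinct axes over the given curves overlap boundedly. So the backtracking between consecutive long segments is $O(\log n)$, and $A$ is $(L,O(\log n))$-quasi-isometrically embedded with $L$ independent of $n$.

If $A$ and $gA$ overlap by a large multiple of $\log n$, the same bounds show that they share a long segment or an axis. Each occurs just once in the graph, so $g\in F$. For $s=n^{-1/2}$, summing over paths with $m$ long segments bounds the Poincar\'e series by
$$Cs^{-1}\sum_m(Cs^{-1}e^{-sn/C})^m<\infty.$$
Since $s\log n\to0$, Proposition~\ref{criterion} applies. Every curve of $F$ other than the given ones has length at least $n/C$.

(4) Let $\gamma$ generate the axis of $g$. The holonomy of the surface extends to the closed free group $\langle\gamma,u_1,\dots,u_l\rangle$, because hyperbolic elements of $\PSL(2,\R)$ have roots. The rotation quasimorphism of the extension certifies efficiency.
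\end{proof}

\section{Saturated subspaces}\label{saturated}

Fix a saturated subspace $W$. Say that a noncyclic subgroup $L$ is {\em inside} $W$ if $B(L)\subset W$. By Lemma~\ref{efficient}, the fundamental group of an efficient surface with boundary in $W$ is inside $W$.

\begin{proposition}\label{structure}
Every subgroup inside $W$ lies in a unique maximal one. Representatives $K$ of the conjugacy classes of maximal ones form a malnormal family. The space $W$ is the $\ell^1$ direct sum of its {\em components} $W_K=W\cap C(K)$, and $B(K)$ is dense in $W_K$.
\end{proposition}
\begin{proof}
Nontrivial intersection generates an equivalence relation on subgroups inside $W$. Let $\mathcal L$ be a class, and $K$ its stabilizer under conjugation. Then $K$ contains every member of $\mathcal L$. We show in three steps that $K$ is inside $W$. All surfaces used are efficient by Lemma~\ref{gen}(4).

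\smallskip
{\em Step 1. If $L,L'\in\mathcal L$ and $(u,u')\in L\times L'$ is generic, then $P(u,u')\in W$.}

If $1\ne g\in L\cap L'$, then $P(g,u)+P(g^{-1},u')$ lies in $W$. It bounds a four-holed sphere with group $\langle g,u,u'\rangle$, so this group is inside $W$. If the assertion holds for $L,L''$ and for $L'',L'$, extend the pair by a generic $u''\in L''$ and argue in the same way with $P(u'',u)+P(u''^{-1},u')$.

\smallskip
{\em Step 2. If moreover $1\ne k\in K$, then $\langle k,u,u'\rangle$ is inside $W$.}

This is the group of a twice-holed torus with boundary
\begin{equation}\label{torus}
P(u,u')+P(ku^{-1}k^{-1},u'^{-1}).
\end{equation}
Both terms lie in $W$ by Step 1, since $kLk^{-1}\in\mathcal L$.

\smallskip
{\em Step 3. $P(k,l)\in W$ for nontrivial $k,l\in K$.}

By Step 2, $\langle l,u,u'\rangle$ and $\langle klk^{-1},kuk^{-1},u'\rangle$ are inside $W$. So \eqref{torus} still lies in $W$ when $u$ is replaced by $lu$, and $\langle k,lu,u'\rangle$ is inside $W$. Now use
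\begin{equation}\label{flip}
P(k,l)=P(l,u)+P(k,lu)-P(kl,u).
\end{equation}

\smallskip
Thus $K$ is the largest member of $\mathcal L$, and malnormality follows from the definition of $\mathcal L$. Given $x\in W$, the two ends of each edge of the graph in Proposition~\ref{persistent} lie in one maximal subgroup. Hence so does the stabilizer of each component. The remaining assertions follow from part (2) of that proposition.
\end{proof}

\begin{lemma}\label{summand}
If $W$ is the $\ell^1$ direct sum of two subspaces, each is a sum of components. In particular their supports are disjoint.
\end{lemma}
\begin{proof}
The projection $\pi$ to one summand satisfies $\pi(x)\preceq x$, so it preserves every saturated subspace of $W$. By density it suffices to show that $\pi$ is scalar on each $B(K)$.

Let $1\ne g\in K$ have axis $\langle\gamma\rangle$, and let $(u,u')$ be generic in $K$. The four terms of the identity
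$$P(g,u)+P(gu,u')=P(u,u')+P(g,uu')$$
belong to the closed subgroups $\langle\gamma,u\rangle$, $\langle gu,u'\rangle$, $\langle u,u'\rangle$ and $\langle\gamma,uu'\rangle$. Reading reduced words in $\langle\gamma,u,u'\rangle$, one sees that any two of these share exactly one curve, the common cuff of the two pants.

Apply $\pi$ to the identity. The image of each term is supported on its three cuffs and is homologically trivial in its subgroup, so it is a multiple of that term. Comparing cuffs shows that the four multiples agree. By \eqref{flip}, any given finitely many pants in $K$ are then eigenvectors with the same eigenvalue as $P(u,u')$.
\end{proof}

\begin{definition}
A {\em piece} is a saturated subspace with exactly one component. Its {\em group} is the corresponding malnormal subgroup $K$, defined up to conjugacy.
\end{definition}

By Lemma~\ref{summand}, pieces are the nonzero saturated subspaces with no proper $\ell^1$ splitting. So {\em surjective isometries take pieces to pieces}. The support of a piece is the set of all curves of its group. If $F$ is closed, $B(F)$ is a piece, and its group is $F$ by Lemma~\ref{transverse}.

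\begin{lemma}\label{freepiece}
Let $W\subset B(F)$ be a piece, with $F$ closed. Then its group $K$ is conjugate into $F$, and $W=B(K)$. Hence $K$ is free of rank $\dim C(K)/W$. If this rank is finite, $K$ is closed.
\end{lemma}
\begin{proof}
The group $K$ is inside $B(F)$, so it is conjugate into $F$. The efficient surfaces which Theorem~\ref{cal} provides for $x\in W$ have groups inside $W$. So they are surfaces in $K$.
\end{proof}

\section{Isometries permute curves}\label{curves}

From now on $T:B(G)\to B(G')$ is a surjective linear isometry. Everything proved for $T$ applies to $T^{-1}$.

\begin{proposition}\label{monomial}
There is a bijection $\sigma$ from curves of $G$ to curves of $G'$, and an extension of $T$ to an isomorphism $C(G)\to C(G')$ which takes the coordinate line of each curve $\gamma$ to that of $\sigma\gamma$.
\end{proposition}
\begin{proof}
Write $\gamma\to\gamma'$ if every saturated $W$ with $\gamma\in\supp W$ has $\gamma'\in\supp TW$. Define $\gamma'\to\gamma$ in the same way using $T^{-1}$. If $\gamma_1\to\gamma'\to\gamma_2$ then $\gamma_1=\gamma_2$, since by Lemma~\ref{gen}(3) a closed subgroup can contain one given curve and avoid another.

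We claim that {\em if $\gamma'\in\supp Tx$, then $\gamma\to\gamma'$ for some $\gamma\in\supp x$}. Suppose not. Write $x=\sum t_i[\gamma_i]$, and choose saturated $W_i$ with $\gamma_i\in\supp W_i$ and $\gamma'\notin\supp TW_i$. Take a generic tuple $(u_i,z)$, with $u_i$ in the maximal subgroup inside $W_i$ containing $\gamma_i$. Then
$$y=x-\sum t_iP(\gamma_i,u_i)=\sum t_i([\gamma_iu_i]-[u_i])$$
still has $\gamma'\in\supp Ty$. For fixed $a,b\in G$ we have
$$P(abu_i,z)-P(bu_i,za)=[abu_i]-[bu_i]-([za]-[z]).$$
Work modulo the pants appearing on the left. Then $h(a)=[za]-[z]$ equals $[abu_i]-[bu_i]$, and consequently $h(ab)=h(a)+h(b)$. As $x$ is homologically trivial, finitely many of these relations give $y=\sum t_ih(\gamma_i)=0$. So $\gamma'\in\supp TB(F)$ for some $F=\langle au_i,zb\rangle$, with $a,b$ in a fixed finite set.

Repeat this with a second tuple, jointly generic with the first, to obtain $F^*$. The family $\{F,F^*\}$ is closed by Corollary~\ref{factors}. So $TB(F)\oplus TB(F^*)$ is a saturated $\ell^1$ sum whose summands both involve $\gamma'$. This contradicts Lemma~\ref{summand} and proves the claim.

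By the claim for $T$ and $T^{-1}$, every curve of either group receives an arrow. Since two successive arrows return to their starting point, the arrows define inverse bijections, and $\supp Tx=\sigma(\supp x)$. Corresponding coordinate functionals on $B(G)$ have the same kernel, so they are proportional.
\end{proof}

We denote the extension by $T$ as well. If $W$ and $TW$ are pieces with groups $K$ and $K'$, then $T$ identifies $C(K)/W$ with $C(K')/TW$. So by Lemma~\ref{freepiece}, if each piece lies in the subspace of a closed subgroup, {\em $K$ and $K'$ are free of the same rank}.

\section{Assembling a homomorphism}\label{patching}

We now construct a homomorphism from generic data, in the spirit of Weil's group chunk theorem \cite{Weil}. Write $kv=kvk^{-1}$ for the action on axes.

\begin{definition}
A {\em configuration} in a noncyclic subgroup $K$ is a tuple $(w_iv_i)$, where the $v_i\subset K$ are fixed axes of $G$ over distinct curves, and $(w_i)$ is generic in $K$. For a configuration $p=(v,w)$ of two axes, let $I(p)$ be the set of pairs of axes $(v',w')$ in $G'$ over $(\sigma v,\sigma w)$ which freely generate the group of the piece $TB(v*w)$. A {\em match} for a configuration is a tuple of axes in $G'$, each pair of which lies in the corresponding set $I$.
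\end{definition}

There are infinitely many curves available in $K$, since generic elements generate axes. Any members of a configuration may be moved by fixed elements of $K$, and $I(kp)=I(p)$.

A basis of a free group of rank two is determined up to conjugacy by the conjugacy classes of its members. So $G'$ acts simply transitively on $I(p)$, if it is nonempty. Moreover a match is determined by its first two axes $v_1',v_2'$. Indeed, two choices for $v_3'$ would differ both by some $a\in v_1'$ and by some $b\in v_2'$. Then $b^{-1}a\in v_3'$, and the curve of $v_3'$ does not occur in $v_1'*v_2'$, so $a=b=1$.

\begin{proposition}\label{patch}
Let $K\le G$ be noncyclic. Suppose that:
\begin{enumerate}
\item[(a)] every configuration of six axes in $K$ has a match;
\item[(b)] for each axis $\langle s\rangle\subset K$ there are a configuration $(p,q)$ of two pairs, a match $(p',q')$, and $s'\in G'$ with $[s']=\pm T[s]$, such that $(s'p',q')$ matches $(sp,q)$.
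\end{enumerate}
Then there are an injective homomorphism $\rho:K\to G'$ and a sign $\varepsilon$ with $[\rho(g)]=\varepsilon T[g]$ for all $g\in K$.
\end{proposition}
\begin{proof}
Matching a configuration $(p,q)$ gives a $G'$-equivariant bijection $m_{p,q}:I(p)\to I(q)$, with $m_{kp,kq}=m_{p,q}$. By (a), $m_{q,r}m_{p,q}=m_{p,r}$ for a configuration $(p,q,r)$. Put
$$H_{k,l}=m_{q,lp}\,m_{kp,q}:I(p)\to I(p).$$
Comparing with a further generic pair shows that $H_{k,l}$ does not depend on $q$. Hence $H_{ak,al}=H_{k,l}$, and $H_{1,kl}=H_{1,l}H_{1,k}$.

Choose $p'\in I(p)$ and define $\rho_n(k)$ by $H_{1,k}(p')=\rho_n(k)p'$, restoring the index $n$. For each $k,l$ we have $\rho_n(kl)=\rho_n(k)\rho_n(l)$ when $n$ is large. The map $m_{p,q}$ intertwines the constructions at $p$ and at $q$, so changing $p$ only conjugates $\rho_n$. Using the configuration in (b), we find $[\rho_n(s)]=\pm T[s]$ for each axis $\langle s\rangle\subset K$ and all large $n$.

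We next take a limit. Given a finite set $E\subset K$ containing $1$, fix one large term $(u_1,u_2,u_3)$ of a generic triple in $K$. For $a\in E$, the elements $au_1,u_2,u_3$ and their pairwise products generate axes, and the first three lie over distinct curves. So their images under $\rho_n$ lie in finitely many conjugacy classes. The distance between the axes of $g$ and $h$ is bounded in terms of $\tau(g),\tau(h),\tau(gh)$. Thus, after conjugation, $\rho_n(u_2)$ and $\rho_n(u_3)$ take finitely many values. The axis of $\rho_n(au_1)$ passes near both their axes, so this element also takes finitely many values. Hence $\rho_n|_E$ has finitely many possibilities up to conjugacy.

Noncyclic subgroups have trivial centralizers, so a diagonal argument gives a homomorphism $\rho$ with $[\rho(s)]=\varepsilon(s)T[s]$ for generators of axes in $K$, where $\varepsilon(s)=\pm1$.

Let $g,h\in K$ lie over distinct curves. After a generic conjugation of $h$, every $g^mh^m$ with $m\ge1$ generates an axis. Then
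$$\rho_*P(g^m,h^m)-\varepsilon(g^mh^m)\,TP(g^m,h^m)=m\bigl(\rho_*-\varepsilon(g^mh^m)T\bigr)([g]+[h])$$
has norm at most $4$ for all $m$. So $\rho_*([g]+[h])=\pm T([g]+[h])$. Taking both $g$ and $h$ to generate axes shows that $\varepsilon$ is constant. Taking $g$ arbitrary then gives $[\rho(g)]=\varepsilon T[g]$, which also implies injectivity.
\end{proof}

\begin{definition}
The isometry $T$ is {\em geometric} on a closed subgroup $F$ if there are an isomorphism $f$ from $F$ onto the group of $TB(F)$, and a sign $\varepsilon$, with $[f(g)]=\varepsilon T[g]$ for all $g\in F$.
\end{definition}

\begin{corollary}\label{local}
If $T$ is geometric on every closed subgroup of rank at least three contained in $K$, the conclusion of Proposition~\ref{patch} holds.
\end{corollary}
\begin{proof}
If $A$ is a noncyclic free factor of such a subgroup $F$, the group of $TB(A)$ is $f(A)$, by Lemma~\ref{transverse} in the free group $f(F)$. So $f$ supplies matches. For (b), take $F=\langle s,p,q\rangle$ and $s'=f(s)$.
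\end{proof}

\section{Proof of rigidity}\label{proof}

\subsection{Recognizing surfaces}

Suppose $Q$ is a hyperbolic surface whose group is closed, and $\partial Q\preceq x$. Then
\begin{equation}\label{restrict}
\Face(x)\cap B(\pi_1Q)=\Face(\partial Q).
\end{equation}
Indeed, for $y$ on the left the norm is additive on $y$ and $t\,\partial Q$, so Theorem~\ref{cal} gives $\|y\|=2\,\rot_Q(y)$. The other inclusion holds by saturation.

\begin{lemma}\label{surface}
Let $Q,Q'$ be hyperbolic surfaces whose groups are closed in $G,G'$, and suppose $T\,\Face(\partial Q)=\Face(\partial Q')$. Then $T\partial Q=\partial Q'$. If $Q$ is planar with at least five boundary components, there is a homeomorphism $f:Q\to Q'$ which agrees with $\sigma$ on simple curves, and satisfies $TB(\pi_1A)=B(\pi_1f(A))$ for every pair of pants $A$ cut off by a simple curve.
\end{lemma}
\begin{proof}
Boundary curves are those whose coefficient does not change sign on the face, so $\sigma$ matches them. By homology $T\partial Q$ is a positive multiple of $\partial Q'$. The groups have equal rank, so the norms agree and the multiple is $1$. In particular $Q$ and $Q'$ are homeomorphic.

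Let $Q$ be planar, and cut it along disjoint essential simple curves into subsurfaces $Q_i$. Each $\pi_1Q_i$ is a free factor, so it is closed. By Lemma~\ref{freepiece} and equality of ranks, $TB(\pi_1Q_i)=B(\pi_1Q_i')$ for a core $Q_i'$ in $Q'$ whose group is closed. By \eqref{restrict} and the first paragraph, $T\partial Q_i=\partial Q_i'$.

The interior cuffs cancel in pairs, so we can glue the $Q_i'$ along them. The result maps to $Q'$ by a local isometry which is a homeomorphism on the boundary, and is therefore an isometry. Thus $\sigma$, and likewise $\sigma^{-1}$, preserves simple curves and disjointness.

By Korkmaz \cite{Korkmaz} and Luo \cite{Luo}, extending Ivanov, an isomorphism between curve complexes of spheres with at least five holes is induced by a homeomorphism. It agrees with $\sigma$ on boundary curves too, since these are determined by the pants containing them.
\end{proof}

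\subsection{When both groups are free}

\begin{proposition}\label{bothfree}
Let $F\le G$ be closed, and suppose $TB(F)\subset B(F')$ for some closed $F'\le G'$. Then $T$ is geometric on $F$.
\end{proposition}
\begin{proof}
Write $F=\pi_1R$ for a hyperbolic surface $R$. By Theorem~\ref{cal} there is an efficient surface $S$ in $F'$ with $\partial S\preceq T\partial R$, whose boundary components lie over $\supp T\partial R$. Give $S$ a hyperbolic metric, and let $M=\pi_1S$. This group is quasiconvex in $G'$ and is inside $TB(F)$.

If $L'\le M$ is closed, with core $Q'$ in $S$, then $T^{-1}B(L')=B(\pi_1Q)$ for a core $Q$ in $R$ whose group is closed. By \eqref{restrict}, Lemma~\ref{surface} applies to $Q'$ and $Q$. We use this to check Proposition~\ref{patch} for $T^{-1}$ and $M$.

In the hyperbolic plane, the axes of a configuration lie far from the origin, with small pairwise Gromov products. They generate a Schottky group with a convex fundamental polygon which contains all the orthogeodesics between them, and has two sides paired across each axis. So the core is planar, the axes are boundary lines, and these orthogeodesics are simple arcs. A simple arc between two boundary components determines a pair of pants cut off by a simple curve. The homeomorphism of Lemma~\ref{surface} therefore gives a match, proving (a).

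For (b), choose two nearby limit points of $M$ on the same side of the axis of $s$. Let their feet on the axis be at positions $t_0<t_1<t_0+\ell$, where $\ell$ is the translation length of $s$. By Lemma~\ref{gen}(2), applied to subgroups with limit sets near these points, there is a configuration $(p,q)$, avoiding the curve of $s$, with $p$ near the first point and $q$ near the second.

The feet of $(p,q)$ lie in an interval shorter than $\ell$, and so do those of $(sp,q)$. The same description of a fundamental polygon thus applies both to $(s,p,q)$ and to $(s,sp,q)$. These generate the same closed group. So a single homeomorphism $f$ of its core matches both $(p,q)$ and $(sp,q)$. As $s$ is a boundary curve of the core, $[f(s)]=\pm T^{-1}[s]$. This proves (b).

We obtain an injection $\rho:M\to G$ with $[\rho(g)]=\varepsilon T^{-1}[g]$. By Lemma~\ref{transverse} we may assume $\rho(M)\le F$. It defines a map $(S,\partial S)\to(R,\partial R)$ of nonzero degree, so $\rho(M)$ has finite index. Let $N\le\rho(M)$ be normal of finite index in $F$, and put $\iota=\rho^{-1}|_N$.

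For $a\in F$, the homomorphisms $\iota$ and $g\mapsto\iota(aga^{-1})$ agree on conjugacy classes. By Theorem~\ref{bv} they differ by conjugation by an element $h(a)$, which is unique. Then $h:F\to G'$ is a homomorphism extending $\iota$, and $[h(g)]=\varepsilon T[g]$ by homogeneity.

The image of $h$ lies in the group $K'$ of $TB(F)$, which is free of the same rank as $F$. It meets every curve of $K'$. By Hall's theorem, a finitely generated subgroup of infinite index in a free group misses some curve. So $h(F)$ has finite index in $K'$, and equality of ranks gives $h(F)=K'$.
\end{proof}

\subsection{The general case}

In general we do not yet know that the group of $TB(F)$ is finitely generated. This is where the collar lemma is needed.

\begin{proposition}\label{allclosed}
The isometry $T$ is geometric on every closed subgroup $F$ of rank at least three.
\end{proposition}
\begin{proof}
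Let $K$ be the group of $TB(F)$. By Proposition~\ref{bothfree}, $T^{-1}$ is geometric on every closed subgroup of $K$. Corollary~\ref{local} and Lemma~\ref{transverse} give an injection $\rho:K\to F$ with $[\rho(g)]=\varepsilon T^{-1}[g]$. We must show that it is onto.

Every axis of $K$ lies in a closed subgroup of $K$, so $\rho$ maps axes onto axes. Also, elements of $K$ with conjugate images are conjugate in $G'$, hence in $K$. It follows that $\rho(K)$ is malnormal in $F$, and contains an axis over every curve of $F$.

Write $F=\pi_1R$ with $R$ planar and hyperbolic. After conjugating $\rho$, we may assume $F$ has a standard basis of boundary elements $x_1,\dots,x_k$ with $v=\langle x_1\rangle=\rho(v')$ for an axis $v'=\langle\gamma'\rangle\subset K$. Let $e$ be a simple arc from the first boundary component to another. It determines a pair of pants with group $A\supset v$, and a splitting $F=A*_cD$ along the third cuff.

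\smallskip
{\em Claim. $A\subset\rho(K)$ for all but finitely many $e$.}

The groups $A$ and $D$ are closed, being free factors. Take the group $K_A$ of $TB(A)$ to contain $v'$. Then $K_A\le K$, and $\rho(K_A)\le A$ by Lemma~\ref{transverse} and malnormality. Conjugating the edge group within $A$, we can assume $c=\rho(c')$ with $c'\subset K_A$. Take the group $K_D$ of $TB(D)$ to contain $c'$. Then $K_D\le K$ and $\rho(K_D)\le D$. Put $K_e=\langle K_A,K_D\rangle$.

We first show that {\em $K_e$ meets a finite subset of $K\setminus v'$ which is independent of $e$}. Choose $\eta$ with $20\eta\|\partial R\|<\tau(\gamma')$, and take $r$ from Lemma~\ref{collar}. Suppose $K_e\setminus v'$ misses a sufficiently large ball. Then every axis in $K_e$ over $\supp T\partial R$, other than $v'$, is at least $r$ from $v'$. So the lemma gives a quasimorphism $\phi$ on $K_e$.

Write $T\partial R=y_A+y_D$ according to the two subsurfaces, regarding the terms as chains in $K_A$ and $K_D$. The terms on $c'$ cancel, so $\phi(y_A)+\phi(y_D)=\pm\tau(\gamma')$. On the other hand, Proposition~\ref{persistent}(2) and the bound $|\phi|=O(\tau)$ give $|\phi(y_A)|\le20\eta\|y_A\|$, and similarly for $y_D$. Since $\|y_A\|+\|y_D\|=\|\partial R\|$, this is a contradiction.

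So there is $g\in\rho(K_A)*_c\rho(K_D)$, outside $v$, for which the boundary line $gv$ is at bounded distance from $v$ in the universal cover of $R$. The pants of $e$ has two cuffs of bounded length. By the formulas for right-angled pentagons, as $e$ becomes long the orthogeodesic from $c$ to itself recedes from $v$. Hence, for all but finitely many $e$, the only essential arc of bounded length in the pants starting at $v$ is the seam from $v$ to $c$.

The geodesic from $v$ to $gv$ therefore leaves the lifted pants through an axis $ac$, with $a\in A$, such that $v$ and $ac$ generate $A$. This axis is the first edge of the path from $A$ to $gA$ in the Bass--Serre tree. By the normal form for $g$, we can take $a\in\rho(K_A)$. So $A\subset\rho(K)$, proving the claim.

\smallskip
For $j\ge2$, choose an essential nonperipheral simple curve crossing the standard arc from boundary $1$ to boundary $j$ once. Twisting the arc $m$ times gives a pair of pants with group $\langle x_1,z^mx_jz^{-m}\rangle$, where $z$ represents the curve. By the claim, $\rho(K)$ contains $z^mx_jz^{-m}$ for two consecutive $m$. Malnormality gives $z\in\rho(K)$, and then $x_j\in\rho(K)$. So $\rho(K)=F$.
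\end{proof}

\subsection{The Norm Rigidity Theorem}

\begin{theorem}[Norm Rigidity Theorem]\label{main}
Let $G$ and $G'$ be noncyclic torsion-free hyperbolic groups, and let $T:B_1^H(G)\to B_1^H(G')$ be a linear bijection preserving $\scl$. Then $T=\pm\rho_*$ for an isomorphism $\rho:G\to G'$. The sign is unique, and $\rho$ is unique up to conjugacy.
\end{theorem}
\begin{proof}
Proposition~\ref{allclosed} and Corollary~\ref{local} give homomorphisms $\rho:G\to G'$ and $\rho':G'\to G$ inducing $\pm T$ and $\pm T^{-1}$ on chains. The squares of $\rho'\rho$ and $\rho\rho'$ preserve every conjugacy class, so they are inner by Theorem~\ref{bv}. Hence $\rho$ is an isomorphism.

For uniqueness, suppose an automorphism $\alpha$ acts as $\pm1$ on $B(G)$. It preserves supports, so it fixes every curve and acts by the same sign on $C(G)$. If the sign is $+$, then $\alpha$ is inner by Theorem~\ref{bv}. If it is $-$, then after an inner automorphism $\alpha$ preserves a closed subgroup $\langle a,b\rangle$ of rank two, and acts as $-1$ on its homology. This action has determinant $1$, so by Nielsen's theorem $\alpha$ preserves the conjugacy class of $aba^{-1}b^{-1}$. That contradicts $\alpha_*=-1$.
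\end{proof}

\begin{corollary}[Mostow Corollary]\label{mostow}
Closed hyperbolic manifolds $M,M'$ of dimension at least three are isometric if and only if $B_1^H(\pi_1M)$ and $B_1^H(\pi_1M')$ are linearly isometric. Every linear isometry from one space onto the other takes each homologically trivial closed geodesic to a closed geodesic of the same length.
\end{corollary}
\begin{proof}
By Mostow's theorem, $\rho$ is induced by an isometry. The sign only reverses orientations of geodesics.
\end{proof}

\subsection{Bounded cohomology}

Let $Q(G)$ be the space of homogeneous quasimorphisms. The quotient $Q(G)/H^1(G;\R)$ is the kernel of $H^2_b(G;\R)\to H^2(G;\R)$. It carries the defect norm, and the topology induced by pointwise convergence on $G$.

\begin{corollary}
A linear isometry $Q(G')/H^1\to Q(G)/H^1$ which is a homeomorphism for pointwise convergence is induced, up to sign, by an isomorphism $G\to G'$.
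\end{corollary}
\begin{proof}
The continuous functionals for this topology form the space $B_1^H$. The adjoint map preserves $\scl$ by Bavard duality, so Theorem~\ref{main} applies.
\end{proof}

Proposition~\ref{persistent} uses that a chain has finite support, and we do not know whether the continuity hypothesis can be removed.

\begin{question}\label{question}
Is a noncyclic torsion-free hyperbolic group determined by the isometry type of the Banach space $H^2_b(G;\R)$ alone?
\end{question}

\end{document}
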